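\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dv}{div}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}

\title{Anticanonical volumes of Fano 3-folds in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every positive characteristic, we bound the anticanonical volume of an $\epsilon$-lc weak Fano 3-fold by an explicit constant times $\epsilon^{-4}$. The exponent is optimal.
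\end{abstract}
\maketitle

\section{Introduction}

Unless stated otherwise, the ground field $k$ is algebraically closed of characteristic $p>0$, and $\epsilon$ is a real number in $(0,1]$.

The weak Borisov--Alexeev--Borisov (BAB) conjecture predicts that the anticanonical volume of an $\epsilon$-lc Fano variety is bounded in terms of $\epsilon$ and the dimension. For surfaces it is due to Alexeev \cite{Alexeev}, in all characteristics. In characteristic zero it was proved by C.~Jiang \cite{Jiang} for 3-folds and by Birkar \cite{B-compl,B-BAB} in general. Still in characteristic zero, Birkar \cite{B-4} gave an explicit bound for 3-folds, and Jiang--Zou \cite{JZ} obtained the bound $3200/\epsilon^4$ for $\epsilon$-klt Fano 3-folds with $\epsilon<\frac13$. Bie--Du--Yu \cite{BDU} have since found the optimal power of $\epsilon$ in every dimension.

Less is known in positive characteristic. For 3-folds there are results under additional hypotheses by Das \cite{Das}, Zhuang \cite{Zhuang} and Sato \cite{Sato}. Recently J.~Liu \cite{Liu} and X.~Jiang \cite{XJiang} proved that $\epsilon$-lc Fano 3-folds are bounded when $p$ is sufficiently large. The approach through complements relies on the minimal model program for 3-folds, and does not reach the smallest characteristics.

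We settle the weak BAB conjecture for 3-folds for every $p$, including $2$, $3$ and $5$, with an explicit bound independent of $p$.

\begin{thm}\label{t-3d}
Let $X$ be a projective 3-fold with $\epsilon$-lc singularities such that $-K_X$ is nef and big. Then
$$
(-K_X)^3\le \max\Big\{\frac{10^4}{\epsilon^4},\ \frac{4\cdot 10^9}{\epsilon^3}\Big\}.
$$
\end{thm}

The exponent $4$ cannot be lowered for any $p$. This is shown by toric Fano 3-folds \cite[Example 6.3]{Ambro}, \cite[Theorem 1.1]{BDU}, whose volumes and log discrepancies do not depend on the characteristic. The numerical constants have not been optimised. As far as we know, no explicit bound was available before, even for large $p$. The theorem concerns volumes only: we do not prove that these 3-folds form a bounded family.

The proof reduces the problem to the following statement about surfaces over a field which need not be perfect. The divisor $\Lambda$ is allowed to have negative coefficients.

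\begin{thm}\label{t-2d}
Let $T$ be a geometrically integral normal projective surface over a field $\kappa$ of characteristic $p$. Assume that
\begin{itemize}
\item $(T,\Lambda)$ is sub-$\epsilon$-lc and $L=-(K_T+\Lambda)$ is nef and big,
\item $0\le D\sim_\Q L$, and $\gamma\in(0,\frac{\epsilon}{25})$ is rational, and
\item $\Lambda+\gamma D$ is effective and $(T,\Lambda+\gamma D)$ is not klt.
\end{itemize}
Then
$$
\gamma\ge \frac{\epsilon^3}{45}\qquad\text{and}\qquad L^2\le \frac{18}{\epsilon}.
$$
\end{thm}

In particular, a geometrically integral $\epsilon$-lc log del Pezzo surface has $\alpha$-invariant at least $\epsilon^3/45$. A bound of this order was proved in characteristic zero in \cite{JZ}. For boundedness of del Pezzo surfaces over imperfect fields see \cite{T-dP,BM,BD}.

As in \cite{Jiang,JZ}, we show that a 3-fold of large volume is birationally fibred over a curve, and then study the generic fibre. We construct the fibration without running an MMP on a 3-fold and without vanishing theorems. Its fibres appear as fixed components of the anticanonical $\Q$-divisors that have large multiplicity at a very general point. That such components exist follows from a form of the connectedness principle, which we prove using Wronskians.

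\section{Proofs of the results}

Our terminology for pairs and sub-pairs is that of \cite{K-sing}, except that $a(w,X,\Delta)$ denotes the \emph{log} discrepancy of a divisorial valuation $w$. Divisors have rational coefficients. Projective log resolutions of 3-folds exist by \cite{CP}. Outside the proof of Theorem \ref{t-2d}, $X$ is as in Theorem \ref{t-3d} and $L=-K_X$. For a log resolution $\pi\colon Y\to X$ we write $K_Y+\Lambda=\pi^*K_X$. We may and do assume that $k$ is uncountable and that $\epsilon$ is rational.

Let $R=\bigoplus_{m\ge 0}R_m$, where $R_m=H^0(X,mL)$ is viewed as a space of rational sections of $\omega_X^{-m}$. For $0\ne f\in R_m$ and a divisorial valuation $w$, put $w(f)=w(\dv f)$. Hasse derivatives with respect to given coordinates are denoted $\partial^{[b]}$.

Two elementary facts about a smooth projective 3-fold $Y$ will be used.

(A) Suppose $\Lambda$ has simple normal crossing support and coefficients at most $1-\epsilon$, and $\Theta\ge0$ has $\mult_y\Theta<\epsilon$. Then $(Y,\Lambda+\Theta)$ is sub-klt near $y$. Indeed, if the centre of $w$ contains $y$, then $a(w,Y,\Lambda)\ge \epsilon\, a(w,Y,0)$ and $w(\Theta)\le (\mult_y\Theta)\,a(w,Y,0)$.

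(B) Let $\cM$ be a linear system and $\eta>0$. The average of sufficiently many general members of $\cM$ has multiplicity at most $\mult_y\cM+\eta$ at every closed point $y$. To see this, stratify $Y$ by the value of $\mult_y\cM$. Counting dimensions on each stratum, at any point at most three of the chosen members have multiplicity larger than $\mult_y\cM$. The claim follows since the multiplicities of members of $\cM$ are bounded.

We begin with connectedness. The filtration in the next proof is the sum of two filtrations studied in \cite{XZ,BLQ}. In characteristic zero its singularities are controlled by the summation formula for multiplier ideals. Here a Wronskian takes the place of that formula.

\begin{prop}\label{p-conn}
Let $0\le\Delta\sim_\Q\gamma L$ with $0<\gamma<1$. Let $\pi\colon Y\to X$ be a log resolution of $(X,\Delta)$, and put $\Delta_Y=\Lambda+\pi^*\Delta$. Assume that some component $E$ of $\Delta_Y$ has coefficient $1$ and meets no component of coefficient larger than $1$. Then $(X,\Delta)$ is lc.
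\end{prop}

\begin{proof}
Let $w$ be the valuation of $E$. Suppose that $a(w',X,\Delta)<0$ for some divisorial valuation $w'$.

\medskip
\emph{Step 1.} We first define the Wronskian and estimate its valuations.
Let $q$ be a power of $p$, let $I=\{0,\dots,q-1\}^3$, and put $M=q^3(q-1)/2$. Thus $\sum_{b\in I}b=(M,M,M)$. Take $f_a\in R_m$ for $a\in I$, where $q^3m\ge M$. Choose a nonzero rational section $\sigma$ of $\omega_X^{-m}$ and a separating transcendence basis $z=(z_1,z_2,z_3)$. Writing $dz=dz_1\wedge dz_2\wedge dz_3$, put
$$
W=\det\big(\partial^{[b]}(f_a/\sigma)\big)_{a,b\in I}\cdot\sigma^{q^3}(dz)^M.
$$
This does not depend on $\sigma$ or $z$. Indeed, on the smooth locus it is the wedge product of the jets of the $f_a$ modulo the $q$-th Frobenius power of the ideal of the diagonal. The bundle of such jets has a filtration whose graded bundle is $\omega_X^{-m}\otimes\operatorname{Sym}\Omega_X/(\text{$q$-th powers of linear forms})$, so its determinant is $\omega_X^{M-q^3m}$. In particular $W$ is regular on the smooth locus, and $W\in R_{q^3m-M}$.

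Let $v$ be the valuation of a prime divisor on a smooth model. Choose $z$ to be \'etale coordinates at its generic point, with $z_1$ defining it. The operators $z^b\partial^{[b]}$ do not decrease $v$, and $v(\dv_X dz)=1-a(v,X,0)$. Therefore
\begin{equation}\label{e-wr}
v(W)\ge\sum_a v(f_a)-M\,a(v,X,0).
\end{equation}

\medskip
\emph{Step 2.} Next we combine $w$ and $w'$ into a filtration.
There is $C$ such that $w'(f)\le Cm$ for all $0\ne f\in R_m$. Fix $s>0$, to be chosen small. For $0\neq f\in R_m$, let $\cF(f)$ be the largest number such that $f$ is a sum of elements $g\in R_m$ with $w(g)+sw'(g)\ge\cF(f)$. Then
\begin{equation}\label{e-F}
w(f)+sw'(f)\le\cF(f)\le w(f)+Csm .
\end{equation}
Since $W$ is multilinear in the $f_a$, \eqref{e-wr} gives
\begin{equation}\label{e-FW}
\cF(W)\ge\sum_a\cF(f_a)-M\alpha,\qquad \alpha:=a(w,X,0)+s\,a(w',X,0).
\end{equation}
Extend $\cF$ to $R$ by taking the minimum over homogeneous components. Then $e^{-\cF}$ is a submultiplicative non-archimedean norm. Let $\Sigma$ be the compact set of semivaluations $u\colon R\to[0,\infty]$ with $u\ge\cF$. The spectral radius formula \cite[Theorem 1.3.1]{Berkovich} says that
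$$
\widehat\cF(f):=\lim_{j\to\infty}\cF(f^j)/j=\min_{u\in\Sigma}u(f).
$$

\medskip
\emph{Step 3.} We now select a suitable element of $\Sigma$.
Cover $Y$ by finitely many charts with \'etale coordinates, such that in each chart every component of $\Lambda$ and of $\pi^*\Delta$ meeting the chart is defined by a coordinate. Take a line bundle $H$ on $Y$ such that $H$ is generated by sections $\phi_i$ and its subsheaf $H(-E)$ is generated by sections $\psi_j$. As $L$ is nef and big, there is $N\ge0$ such that $L-\eta N$ is ample for all $\eta\in(0,1]$.

Choose $g_0\in R_d$, with $d>0$, such that $U=X\setminus\Supp\dv g_0$ is affine and disjoint from $\Delta$ and $N$, and such that $\pi$ is an isomorphism over $U$. We also require that $g_0\rho\in R_d$ whenever $\rho$ is a coordinate of one of the charts, or one of $\phi_i/\phi_1$, $\psi_j/\phi_1$. Let $S$ be the finite set consisting of $g_0$ and these products. None of these choices depends on $s$.

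The function
$$
h(c)=\min_{u\in\Sigma}\sum_{g\in S}c_g\,u(g),\qquad c\in\R_{>0}^S,
$$
is concave and homogeneous, and equals $\widehat\cF(\prod g^{c_g})$ at integral points. By \eqref{e-F}, $h(c)\le\sum c_g(w(g)+Csd)$. Pick $c\in(1,2)^S$ at which $h$ is differentiable, and pick $u\in\Sigma$ attaining $h(c)$. Then
\begin{equation}\label{e-close}
0\le u(g)-w(g)\le 2|S|Csd\qquad(g\in S),
\end{equation}
and the gradient of $h$ at $c$ is $(u(g))_g$. Put $P_j=\prod g^{\lfloor jc_g\rfloor}$. Differentiability and homogeneity give
\begin{equation}\label{e-tight}
u(P_jg)-\widehat\cF(P_jg)\to0\quad\text{as } j\to\infty\qquad(g\in S).
\end{equation}

Since $u(g_0)$ is finite, $u$ induces a semivaluation on $\cO(U)=R[1/g_0]_0$, that is, a valuation on the residue field of a point of $U$. It has centres on $X$ and on $Y$, and can be evaluated on $\Q$-Cartier divisors. There is a real number $\beta$ such that
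$$
u(f)=u(\dv f)+\beta m\qquad(0\neq f\in R_m).
$$
For rational $\eta\in(0,1]$, the ampleness of $L-\eta N$ gives such an $f$ with $u(\dv f)=m\eta\,u(N)$. As $u(f)\ge0$ and $u(N)<\infty$, we get $\beta\ge0$.

Moreover $u(E)=\min_j u(\psi_j/\phi_1)-\min_i u(\phi_i/\phi_1)$, and the same formula computes $w(E)=1$. By \eqref{e-close} we can fix $s$ so small that $u(E)>0$. Then the centre of $u$ on $Y$ lies in $E$.

\medskip
\emph{Step 4.} Finally we derive a contradiction.
Let $z$ be the coordinates of a chart containing the centre of $u$. Fix $\eta>0$. Put $h_0=P_jg_0$ and $h_i=h_0z_i$, with $j$ large. By \eqref{e-tight} there is $C'$ such that
$$
\cF(h_i^l)\ge l(u(h_i)-\eta)-C'\qquad(l\ge0,\ 0\le i\le 3).
$$
Apply \eqref{e-FW} to
$$
f_a=h_0^{3(q-1)-|a|}h_1^{a_1}h_2^{a_2}h_3^{a_3}=h_0^{3(q-1)}z^a .
$$
The matrix $(\partial^{[b]}z^a)$ is unitriangular, so $W=h_0^{6M}(dz)^M$. On the chart we have $\pi^*\dv_Xdz=\Lambda$. Hence
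$$
6u(h_0)+u(\Lambda)-\beta=\frac{u(W)}{M}\ge\frac{\cF(W)}M\ge 6u(h_0)+\sum u(z_i)-6\eta-\frac{4C'q^3}{M}-\alpha .
$$
Letting $q\to\infty$ and then $\eta\to0$, we obtain
$$
\sum u(z_i)-u(\Lambda)+\beta\le\alpha.
$$
On the other hand, \eqref{e-F} applied to a section defining a multiple of $\Delta$ gives
$u(\Delta)+\gamma\beta\ge w(\Delta)+sw'(\Delta)$. Subtracting,
$$
\sum u(z_i)-u(\Delta_Y)+(1-\gamma)\beta\le a(w,X,\Delta)+s\,a(w',X,\Delta)<0 .
$$
But the components of $\Delta_Y$ containing the centre of $u$ meet $E$, so their coefficients are at most $1$. Thus the left hand side is non-negative, a contradiction.
\end{proof}

\begin{lem}\label{l-conn}
Let $\pi\colon Y\to X$ be a log resolution and $\Phi\subset Y$ a closed subset. Let $0\le\Delta\sim_\Q\gamma L$ and $0\le\Delta'\sim_\Q\gamma'L$ with $\gamma+\gamma'<1$. Assume that
\begin{itemize}
\item $(X,\Delta')$ is not lc,
\item $(Y,\Lambda+\pi^*\Delta')$ is sub-klt near $\Phi$, and
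\item the non-klt locus of $(Y,\Lambda+\pi^*(\Delta+\Delta'))$ meets $\Phi$.
\end{itemize}
Then some irreducible component of this locus meets $\Phi$ and is not contained in $\Phi$.
\end{lem}

\begin{proof}
Otherwise there is a neighbourhood $V$ of $\Phi$ in which this locus lies inside $\Phi$ and $(Y,\Lambda+\pi^*\Delta')$ is sub-klt. Let $c\in(0,1]$ be the largest number such that $(Y,\Lambda+\pi^*(c\Delta+\Delta'))$ is sub-lc on $V$. It is rational, and is computed by a divisor $E$ on a log resolution. The image of $E$ on $Y$ is contained in $\Phi\subset V$, so $E$ meets no component of coefficient larger than $1$. By Proposition \ref{p-conn}, $(X,c\Delta+\Delta')$ is lc. This contradicts the first assumption.
\end{proof}

We need some language for very general points. Fix a countable algebraically closed field $k_0\subset k$ over which $X$ is defined. Call a closed point of a variety defined over $k_0$ \emph{generic} if it lies in no proper closed subset defined over $k_0$. The group $\operatorname{Aut}(k/k_0)$ acts transitively on the generic points, and it preserves multiplicities and intersection numbers. The images of a subvariety $G\subset X$ under this group are its \emph{conjugates}. Let $k_G$ be the algebraic closure of the field generated over $k_0$ by the Hilbert point of $G$. A point is \emph{generic on $G$} if it lies on $G$ but in no proper closed subset of $G$ defined over $k_G$.

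\begin{lem}\label{l-fib}
Let $G\subsetneq X$ be a subvariety through a generic point $x$. Assume that no generic point of $X$ is generic on two different conjugates of $G$. Then there are a log resolution $Y\to X$ and a contraction $\varphi\colon Y\to Z$, both defined over $k_0$, such that the fibre through $x$ is supported on the birational transform of $G$. The general fibres are supported on birational transforms of integral flat deformations of $G$.
\end{lem}

\begin{proof}
Let $H$ be the smallest closed subvariety of the Hilbert scheme which is defined over $k_0$ and contains $[G]$. Shrink $H$ so that the universal family $U\to H$ has integral fibres. The generic points of $U$ are the pairs consisting of a conjugate of $G$ and a point generic on it. The map $U\to X$ is dominant, and the generic points of $U$ are dense in its fibre over $x$. By assumption this fibre is therefore a single point. So $U\to X$ is generically finite and purely inseparable, and $k_0(H)^q\subset k_0(X)$ for some power $q$ of $p$.

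Let $Z$ be a normal projective model of the algebraic closure of $k_0(H)^q$ in $k_0(X)$, and let $Y$ resolve $X\dashrightarrow Z$. The general fibres of $\varphi$ are irreducible of dimension $\dim G$, and $\varphi$ contracts the general members of the family to points. The lemma follows.
\end{proof}

For a smooth point $x\in X$ and a number $\theta>0$, put
$$
\cD(x,\theta)=\{D\mid 0\le D\sim_\Q L,\ \mult_xD\ge\theta\}.
$$
This set is non-empty if $L^3>\theta^3$. By a \emph{fixed divisor} of $\cD(x,\theta)$ we mean a prime divisor which passes through $x$ and is a component of every member. From now on
$$
t=100/\epsilon .
$$
The next proof plays two divisors of large multiplicity against connectedness, as is done in characteristic zero in \cite{B-compl,B-4}.

\begin{prop}\label{p-fixed}
If $L^3>t^3$ and $x\in X$ is generic, then $\cD(x,t)$ has a fixed divisor.
\end{prop}

\begin{proof}
Suppose that this fails at one generic point, hence at all of them. Fix $D'\in\cD(x',t)$ for some smooth point $x'$, and put $\Delta'=\frac4tD'$. Then $(X,\Delta')$ is not lc. Take a generic point $x\notin\Supp D'$.

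Let $B$ be the intersection of the supports of the members of $\cD(x,t)$. No component of $B$ through $x$ is a surface. Let $B'\subset B$ be the set of smooth points of $X$ at which all members have multiplicity at least $t/4$. By noetherianity, finitely many members suffice to define both $B$ and $B'$. Their multiples span a linear system $\cM\subset|mL|$ with base locus $B$, such that $\frac1m\cM\subset\cD(x,t)$ and $\mult_y\cM<mt/4$ at all smooth points $y\notin B'$.

\medskip
\emph{Step 1.} We show that $x$ is not an isolated point of $B'$.
If it were, (B) would give $D\in\cD(x,t)$ with multiplicity less than $t/4$ at all points $y\neq x$ near $x$. Then $x$ would be an isolated point of the non-klt locus of $(X,\frac4tD+\Delta')$. This contradicts Lemma \ref{l-conn} with $\Phi=\{x\}$. So there is an irreducible curve $\Gamma$ through $x$ whose general point lies in $B'$.

\medskip
\emph{Step 2.} We show that $\Gamma$ is a fibre of a fibration.
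A very general point $y\in\Gamma$ is generic in $X$, and $\Gamma$ is the only component of $B$ through $y$. Since $t/4>6$, every curve through $y$ of $L$-degree at most $6$ lies in $B$, and hence equals $\Gamma$. Such a curve exists. Indeed, by the theorem of Miyaoka--Mori \cite[Theorem II.5.8]{K-rat}, if $C$ is a complete curve in the smooth locus with $-K_X\cdot C>0$, then each point of $C$ lies on a rational curve of $L$-degree at most $6(L\cdot C)/(-K_X\cdot C)=6$. We apply this to a complete intersection curve through $y$.

Thus $L\cdot\Gamma\le6$, and every generic point lies on exactly one curve of $L$-degree at most $6$. Lemma \ref{l-fib} gives $\pi\colon Y\to X$ and $\varphi\colon Y\to Z$, with $Z$ a surface. Let $\Phi$ be the birational transform of $\Gamma$. It is the support of the fibre over the generic point $\varphi(x)$. Over a neighbourhood $Z^\circ$ of this point, $\varphi$ is flat and its reduced fibres are irreducible curves of $\pi^*L$-degree at most $6$.

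\medskip
\emph{Step 3.} We make $\Phi$ an isolated non-klt centre.
By (B) there is $D\in\cD(x,t)$ with $\mult_y\pi^*D\le\frac1m\mult_y\pi^*\cM+1$ for all $y\in Y$. Put $\Delta=\frac8tD$. As $\mult_\Gamma\Delta\ge2$, the non-klt locus of $(Y,\Lambda+\pi^*(\Delta+\Delta'))$ contains $\Phi$. Since $\pi^*D'$ does not contain $\Phi$, its multiplicity is at most $6$ at the points of $\Phi$, and hence near $\Phi$. By (A), $(Y,\Lambda+\pi^*\Delta')$ is sub-klt near $\Phi$.

Let $C\neq\Phi$ be any irreducible curve meeting $\Phi$. Then $\varphi(C)$ is a curve, and $\varphi^{-1}(\varphi(C)\cap Z^\circ)$ is an irreducible surface through $x$. This surface is not in the base locus of $\pi^*\cM$. So neither is the reduced fibre through a general point $y\in C$. Intersecting with that fibre gives $\mult_y\pi^*\cM\le6m$. Therefore
$$
\mult_y\pi^*(\Delta+\Delta')\le\frac{8\cdot7+4\cdot6}{t}<\epsilon ,
$$
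and by (A) the curve $C$ is not in the non-klt locus. This contradicts Lemma \ref{l-conn}.
\end{proof}

A fixed divisor might a priori occur with a very small coefficient. The next lemma shows that this happens only when large multiplicity at $x$ imposes correspondingly few conditions. Part (1) uses the Frobenius trace in the manner of \cite{MS}. Part (2) is a substitute for the differentiation argument of \cite{EKL}.

Let $n$ be the least positive integer for which there are $s_0,\dots,s_3\in R_n$ such that the $s_i/s_0$, $1\le i\le 3$, form a separating transcendence basis of $k(X)$. It exists because $L$ is big. We can take the $s_i$ to be defined over $k_0$.

\begin{lem}\label{l-cost}
Let $x\in X$ be generic.
\begin{enumerate}
\item The sections with multiplicity at least $4tm$ at $x$ form a subspace of $R_m$ of codimension at most $\frac{96t^2}{n}m^3+o(m^3)$.
\item A fixed divisor $G$ of $\cD(x,t)$ has coefficient at least $\frac1{4n}$ in every member of $\cD(x,4t)$.
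\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose local coordinates $z$ at $x$, and trivialise $\omega_X$ by $dz$. For $0\ne f\in R_m$ let $\nu(f)\in\Z^3$ be the least exponent in its Taylor expansion, for the graded lexicographic order. As $L$ is big, the semigroup of all $(\nu(f),m)$ generates $\Z^4$ as a group. Let $P$ be its Okounkov body, and let $P'$ be the part of $P$ where the sum of the coordinates is at most $4t$. The codimension in question is the number of values $\nu(f)$, $f\in R_m$, with $|\nu(f)|<4tm$. So it is at most $\vol(P')m^3+o(m^3)$.

We claim that the interior of $P$ contains no translate of $[0,\frac2n]^3$. Otherwise the interior of $nP$ contains lattice points $a_0$ and $a_i=a_0+e_i$ for $i=1,2,3$, where the $e_i$ are the standard basis vectors. By \cite[Theorem 1.6]{KK}, the semigroup contains all sufficiently large lattice points of any closed subcone lying, apart from the origin, in the interior of its cone. So for a large power $q$ of $p$ there are $f_i\in R_{qn-1}$ with $\nu(f_i)=qa_i-\mathbf 1$, where $\mathbf 1=(1,1,1)$.

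The trace of Frobenius, twisted by $\omega_X^{-n}$, gives a map $R_{qn-1}\to R_{n-1}$. It sends $z^{qa-\mathbf 1}$ to $z^{a-\mathbf 1}$ and kills all monomials not of this form. Hence the images $g_i$ of the $f_i$ satisfy $\nu(g_i)=a_i-\mathbf 1$. The monomials in $g_1/g_0,g_2/g_0,g_3/g_0$ with exponents less than $p$ have distinct values modulo $p$, so they are linearly independent over $k(X)^p$. Thus the $g_i/g_0$ form a separating transcendence basis. This contradicts the choice of $n$, or the equality $R_0=k$ when $n=1$. The claim is proved.

Intersecting a convex subset of $[0,4t]^3$ with its translate by $\frac2ne_i$ removes volume at most $\frac2n(4t)^2$. Do this to $P'$ for $i=1,2,3$ in turn. By the claim, what remains has empty interior. Hence $\vol(P')\le 96t^2/n$.

(2) Put $y_i=s_i/s_0$ and $J=s_0^4\,dy_1\wedge dy_2\wedge dy_3$. View $s_0,\dots,s_3$ as functions on the $\mathbb G_m$-bundle $\operatorname{Spec}\bigoplus_{j\in\Z}\cO(jnL)$ over the smooth locus of $X$. Locally their Jacobian determinant is $J$ times a unit. In particular $J\in R_{4n-1}$. By the formal inverse function theorem, a Hasse derivative of order $|b|$ with respect to the $s_i$ preserves regular functions after multiplication by $J^{2|b|}$. It follows that for $f\in R_{nl}$,
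$$
f_b:=J^{2|b|}s_0^{\,l-|b|}\,\partial_y^{[b]}(f/s_0^l)\in R_{nl+(7n-2)|b|}.
$$
Since $x$ is generic, $s_0J$ does not vanish at $x$. So the $y_i$ are \'etale coordinates at $x$ and at the general point of $G$.

Suppose that $\frac1{nl}\dv f\in\cD(x,4t)$ and that $f$ has order $j<l/4$ along $G$. There is $b$ with $|b|=j$ such that $f_b$ does not vanish on $G$. The degree of $f_b$ is at most $3nl$, and its multiplicity at $x$ is at least $4tnl-j\ge3tnl$. So $f_b$ gives a member of $\cD(x,t)$ not containing $G$, a contradiction.
\end{proof}

\begin{prop}\label{p-fibration}
Assume $L^3>4\cdot10^9/\epsilon^3$. Then there are a log resolution $\pi\colon Y\to X$ and a contraction $\varphi\colon Y\to Z$ onto a smooth curve such that $\pi^*L-tF$ is big, where $F$ is a general fibre.
\end{prop}

\begin{proof}
The assumption says $L^3>4000t^3$. By Proposition \ref{p-fixed}, $\cD(x,t)$ has a fixed divisor $G$ for generic $x$. Let $r=\lceil5nt\rceil\le 6nt$. Choose successively generic points $x_1,\dots,x_r$ and conjugates $G_i$ of $G$, such that $G_i$ is a fixed divisor of $\cD(x_i,t)$ and $x_i\notin G_j$ for $j<i$. The $G_i$ are then distinct. Since
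$$
r\cdot\frac{96t^2}{n}\le576t^3<\frac{L^3}{6},
$$
Lemma \ref{l-cost}(1) gives a divisor lying in all the $\cD(x_i,4t)$. By Lemma \ref{l-cost}(2) it is at least $\frac1{4n}\sum G_i$.

On any resolution $\pi$ defined over $k_0$, the birational transforms of the $G_i$ are conjugate to the birational transform $\widetilde G$ of $G$, so they are numerically equivalent to it. Hence $\pi^*L-\frac{5t}4\widetilde G$ is pseudo-effective, and $\pi^*L-t\widetilde G$ is big.

Consequently, for each conjugate $G'$ of $G$ there is $D_{G'}\sim_\Q L$ with $D_{G'}\ge tG'$, and we can take it defined over $k_{G'}$. If a generic point $y\in X$ is generic on $G'$, then $D_{G'}\in\cD(y,t)$, and $G'$ is its only component through $y$. By Proposition \ref{p-fixed}, this cannot happen for two different conjugates. So Lemma \ref{l-fib} applies to $G$ and gives $\varphi\colon Y\to Z$, with $Z$ a curve. The geometric generic fibre of a contraction onto a curve is integral \cite[Corollary 7.3]{Badescu}. Thus $F\equiv\widetilde G$.
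\end{proof}

We turn to surfaces, for which the MMP is available over any field \cite{T-mmp}. The device in Step 1 below, of truncating the boundary and running an MMP that makes the excess relatively ample, is taken from \cite[proof of Proposition 2.1]{B-4}. The lattice point argument in Step 3 is of the kind used for toric varieties in \cite{Ambro}.

\begin{proof}[Proof of Theorem \ref{t-2d}]
Put $\Delta=\Lambda+\gamma D$. The divisor $D$ has positive order at every non-klt place of $(T,\Delta)$. So, after an arbitrarily small increase of $\gamma$, we can assume that $(T,\Delta)$ is not lc.

\medskip
\emph{Step 1.} We reduce to a surface of Picard number one.
Take a $\Q$-factorial dlt model $(T',\Pi)\to T$. The pullback of $K_T+\Delta$ is $K_{T'}+\Pi+N$, where $N\ne0$ is effective and supported in $\lfloor\Pi\rfloor$. We have
$$
K_{T'}+\Pi\equiv-N-(1-\gamma)L_{T'} .
$$
Pushdowns of nef divisors on surfaces are nef. So every extremal ray positive on $N$ is $(K+\Pi)$-negative, on $T'$ and on the subsequent models. Such a ray exists as long as $N\ne0$, and a birational contraction of such a ray cannot contract all of $N$. Contracting these rays, we arrive at a Mori fibre space $V\to B$ with $(V,\Pi_V)$ $\Q$-factorial dlt, and with a relatively ample component $E$ of $N_V$. In particular $(V,E)$ is plt. We define $L_V,D_V,\Lambda_V,\Delta_V$ by pulling back to $T'$, crepantly for the last two, and pushing down.

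The coefficient of $E$ is larger than $1$ in $\Delta_V$ and at most $1-\epsilon$ in $\Lambda_V$. So its coefficient $\mu$ in $D_V$ exceeds $\epsilon/\gamma>25$. If $B$ were a curve, $D_V$ would have degree at most $2/(1-\gamma)<3$ on the generic fibre, which is impossible. Hence $\rho(V)=1$.

The numerically trivial sub-pairs $(T,\Lambda+D)$ and $(V,\Lambda_V+D_V)$ have the same log discrepancies. Since $D$ is nef, the negativity lemma gives $w(D)\le w(D_V)$ for every divisorial valuation $w$. Using $\Lambda_V\ge E-\gamma D_V$, we get
\begin{equation}\label{e-main}
\epsilon\le a(w,T,\Lambda)\le a(w,V,\Lambda_V)\le a(w,V,E)+\gamma\, w(D_V).
\end{equation}

\medskip
\emph{Step 2.} We describe the valuations to which \eqref{e-main} will be applied.
Put $\kappa_E=H^0(E,\cO_E)$, and measure degrees on $E$ over $\kappa_E$. Let $e=\deg E|_E$ and $\lambda=\deg L_V|_E$. Both are positive. Writing $D_V=\mu E+D'$, we have $\mu\le\lambda/e$ and $\deg D'|_E\le\lambda$.

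We use the classification of plt surface pairs \cite[3.35, 3.36]{K-sing}. The curve $E$ is regular. On the minimal resolution of a singular point $P\in E$ of $V$, the transform $C_0$ of $E$ and the exceptional curves form a simple normal crossing chain $C_0,C_1,\dots,C_l$. Here $C_i\simeq\PP^1_{\kappa(P)}$ for $i\ge1$, and the nodes are rational over $\kappa(P)$. The different has coefficient $1-1/m_P$ at $P$, where $m_P$ is the determinant of the chain.

Put $x_i=\operatorname{ord}_{C_i}E$, $y_i=a(C_i,V,E)$ and $v_i=(x_i,y_i)$. Then $v_0=(1,0)$, all $x_i$ lie in $\frac1{m_P}\Z$, and $v_1=(a_P/m_P,1/m_P)$ for an integer $a_P$. Extend the chain by a curve germ transversal to $C_l$ at a rational point, and put $v_{l+1}=(0,1)$. Adjunction gives $v_{i-1}+v_{i+1}=b_iv_i$, where $-b_i=C_i^2$ over $\kappa(P)$. So consecutive vectors are bases of the lattice
$$
\{(x,j/m_P)\mid j\in\Z,\ x\equiv ja_P/m_P \bmod\Z\}.
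$$
As $(0,1)$ is primitive in it, $a_P$ is prime to $m_P$.

Blowing up a node inserts the sum of the two adjacent vectors and preserves these relations. So we can make any primitive lattice vector with positive entries appear among the $v_i$. The numbers $o_i=\operatorname{ord}_{C_i}D'$ satisfy $o_0=0$ and $o_{i-1}+o_{i+1}\le b_io_i$. Hence $o_i/y_i$ is non-increasing for $i\ge1$. Also $o_1\le\deg D'|_E\le\lambda$, so $o_i\le\lambda m_Py_i$. Now \eqref{e-main} gives
\begin{equation}\label{e-lattice}
\epsilon\le\frac{j}{m_P}+\gamma\lambda\Big(\frac xe+j\Big)
\qquad\text{if } x>0,\ j\in\Z_{\ge0},\ x\equiv \frac{ja_P}{m_P}\bmod\Z .
\end{equation}
For $j=0$ this comes from $w=\operatorname{ord}_E$, and holds even if $V$ is regular along $E$.

\medskip
\emph{Step 3.} We bound $\gamma$ from below.
List the pairs $(m_P,a_P)$, each repeated $[\kappa(P):\kappa_E]$ times, as $(m_i,a_i)$ with $m_1\ge m_2\ge\cdots$. Pad the list with pairs $(1,0)$. Since $\Delta_V\ge E$ and $\rho(V)=1$, adjunction gives
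$$
0<(1-\gamma)\lambda\le2-\sum\Big(1-\frac1{m_i}\Big).
$$
So $m_i=1$ for $i\ge4$. Put $m=m_1$ and $m'=\operatorname{lcm}(m_2,m_3)$. Either $m_3=1$, or $(m_1,m_2,m_3)$ is one of $(m,2,2)$, $(3,3,2)$, $(4,3,2)$, $(5,3,2)$, in which case $m'\le6$. In all cases the right hand side is at most $2/m'$, so $\lambda\le3/m'$. The self-intersection of the transform of $E$ on the minimal resolution is an integer. Hence
\begin{equation}\label{e-cong}
e\equiv\frac{a_1}{m_1}+\frac{a_2}{m_2}+\frac{a_3}{m_3}\bmod\Z,\qquad\text{and so}\qquad e\ge\frac1{mm'} .
\end{equation}

If $m>1$, apply \eqref{e-lattice} at the first point of the list with $(x,j)=(m'e,m')$. This gives $\epsilon\le m'/m+6\gamma$. Therefore
\begin{equation}\label{e-ratio}
m/m'\le2/\epsilon ,
\end{equation}
which is also true when $m=1$.

By Minkowski's theorem on linear forms there is $(x,j)\ne(0,0)$ with
$$
j\in\Z,\qquad x\equiv\frac{ja_1}{m}\bmod\Z,\qquad |j|<\frac{\epsilon m'}6,\qquad0\le x\le\frac6{\epsilon m'}.
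$$
If $j\neq0$, then $m'>6$. In that case $m_3=1$ and $m'=m_2\le m$, so $0<|j|<m$ and $x\neq0$. Thus $x>0$ in all cases. If $j\ge0$, apply \eqref{e-lattice} to $(x,j)$ at the first point. If $j<0$, then $x+|j|e\equiv|j|a_2/m_2$ by \eqref{e-cong}, and we apply \eqref{e-lattice} to $(x+|j|e,|j|)$ at the second point. Either way, \eqref{e-cong} and \eqref{e-ratio} give
$$
\epsilon\le\frac\epsilon6+\frac{3\gamma}{m'}\Big(\frac xe+2|j|\Big)
\le\frac\epsilon6+\gamma\Big(\frac{18m}{\epsilon m'}+\epsilon\Big)\le\frac\epsilon6+\frac{37\gamma}{\epsilon^2}.
$$
Hence $\gamma\ge\epsilon^3/45$.

\medskip
\emph{Step 4.} It remains to bound $L^2$.
Let $d=[\kappa_E:\kappa]$. As $L_V\equiv\frac\lambda eE$, we have $L^2\le L_V^2=d\lambda^2/e$. Let $W\to V$ be the minimal resolution. The crepant boundary $\Delta_W$ is effective, and $-(K_W+\Delta_W)$ is numerically the pullback of $(1-\gamma)L_V$. An MMP on $K_W$ ends with a regular del Pezzo surface $W_0$ or with a fibration over a curve $B$.

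In the first case $K_{W_0}^2\le9$, because $W_0$ is geometrically reduced \cite[Theorem 1.2]{T-dP}. So $(1-\gamma)^2L_V^2\le\vol(-K_W)\le9$, and $L^2\le10$.

In the second case the pullback of $L_V$ has degree less than $3$ on the generic fibre of $W\to B$. The pullback of $E$ has a horizontal component $C$, with coefficient at least $1/m$. The function field of $C$ contains both $\kappa_E$ and $\kappa(B)$. These are linearly disjoint over $\kappa$, since $B$ is geometrically integral. So $C$ has degree at least $d$ over $B$. Thus $\frac\lambda e\cdot\frac dm\le3$, and
$$
L^2\le\frac{d\lambda^2}e\le3m\lambda\le\frac{9m}{m'}\le\frac{18}\epsilon .
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-3d}]
Assume $L^3>4\cdot10^9/\epsilon^3$, and take $\pi\colon Y\to X$, $\varphi\colon Y\to Z$ and $F$ from Proposition \ref{p-fibration}. Let $\tau>t$ be the largest number for which $\pi^*L-\tau F$ is pseudo-effective. Filtering $H^0(m\pi^*L)$ by the order of vanishing along $F$ gives
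$$
h^0(m\pi^*L)\le(m\tau+1)\,h^0(F,m\pi^*L|_F)
$$
for divisible $m$. Hence
\begin{equation}\label{e-vol}
L^3\le3\tau\,(\pi^*L)^2\cdot F .
\end{equation}

\emph{Step 1.} We produce a horizontal non-klt centre.
Fix a rational $\tau'\in(t,\tau)$ and put $\gamma=4/\tau'$, so that $\gamma<\epsilon/25$. Choose $0\le D_2\sim_\Q L$ with $\pi^*D_2\ge\tau'F_2$ for a general fibre $F_2$. Then choose a fibre $F_1$ which is general with respect to $D_2$, and $0\le D_1\sim_\Q L$ with $\pi^*D_1\ge\tau'F_1$. Put $D=\frac12(D_1+D_2)$.

We claim that the non-klt locus of $(Y,\Lambda+\gamma\pi^*D)$ dominates $Z$. This is clear if the non-klt locus of $(Y,\Lambda+\frac\gamma2\pi^*D_2)$ does. Otherwise the latter locus is disjoint from $F_1$. Lemma \ref{l-conn} then applies with $\Phi=F_1$, $\Delta=\frac\gamma2D_1$ and $\Delta'=\frac\gamma2D_2$. It gives a component meeting $F_1$ but not contained in it, and such a component dominates $Z$.

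\medskip
\emph{Step 2.} We check the hypotheses of Theorem \ref{t-2d} on the generic fibre.
Let $\kappa=k(Z)$ and let $S$ be the generic fibre of $\varphi$. It is regular and geometrically integral. Let $T$ be the normalisation of the image of $S$ in $X\times_k\kappa$. The map $S\to T$ is birational, and $K_S+\Lambda|_S\sim_\Q-\pi^*L|_S$ is pulled back from $T$. Pushing down to $T$, we get a sub-$\epsilon$-lc sub-pair $(T,\Lambda_T)$ with $L_T=-(K_T+\Lambda_T)$ nef and big, and a divisor $0\le D_T\sim_\Q L_T$. Moreover $L_T^2=(\pi^*L)^2\cdot F$. By Step 1, $(T,\Lambda_T+\gamma D_T)$ is not sub-klt.

We must show that $\Lambda_T+\gamma D_T\ge0$. It is enough to consider a horizontal $\pi$-exceptional prime divisor $E$ such that $E|_S$ is not contracted on $T$. Its centre on $X$ is a curve $C$, and $E\to C\times Z$ is dominant. Localise at the generic point of $C$. Then $X$ becomes a normal surface germ with resolution $Y$, the Cartier divisor $F_1$ is nef over $X$, and $F_1\cdot E>0$.

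Suppose that an exceptional curve $P$ has $(K_Y+F_1)\cdot P<0$. Then $P$ is a $(-1)$-curve over $H^0(P,\cO_P)$. Over this field $F_1\cdot P$ is a non-negative integer smaller than $1$, so it is zero. Contracting such curves one at a time, we reach a regular surface $Y'$ over $X$ on which $K_{Y'}+F_1$ is nef over $X$, and on which $E$ survives. The pushdown of $\Lambda+\gamma\pi^*D-F_1$ to $Y'$ is numerically equivalent to $-(K_{Y'}+F_1)$ over $X$, and its pushdown to $X$ is effective. By the negativity lemma it is effective on $Y'$. So $E$ has non-negative coefficient in $\Lambda+\gamma\pi^*D$, as required.

\medskip
\emph{Step 3.} We conclude.
Theorem \ref{t-2d} gives $4/\tau'\ge\epsilon^3/45$ and $(\pi^*L)^2\cdot F\le18/\epsilon$. Letting $\tau'$ tend to $\tau$, we get $\tau\le180/\epsilon^3$. By \eqref{e-vol},
$$
(-K_X)^3\le3\cdot\frac{180}{\epsilon^3}\cdot\frac{18}{\epsilon}<\frac{10^4}{\epsilon^4}.
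$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alexeev}
V. Alexeev, \emph{Boundedness and $K^2$ for log surfaces}, Internat. J. Math. 5 (1994), 779--810.

\bibitem{Ambro}
F. Ambro, \emph{Variation of log canonical thresholds in linear systems}, Int. Math. Res. Not. (2016), no. 14, 4418--4448.

\bibitem{Badescu}
L. B\u{a}descu, \emph{Algebraic surfaces}, Universitext, Springer, 2001.

\bibitem{Berkovich}
V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem{BM}
F. Bernasconi, G. Martin, \emph{Bounding geometrically integral del Pezzo surfaces}, arXiv:2306.07000.

\bibitem{BD}
S. Bhutani, S. Das, \emph{Boundedness of geometrically integral $\epsilon$-klt del Pezzo surfaces}, arXiv:2609.24968.

\bibitem{BDU}
P. Bie, P. Du, Z. Yu, \emph{Sharp polynomial upper bounds for anticanonical volumes}, arXiv:2610.10537.

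\bibitem{B-compl}
C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. (2) 190 (2019), 345--463.

\bibitem{B-BAB}
C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. (2) 193 (2021), 347--405.

\bibitem{B-4}
C. Birkar, \emph{Anticanonical volumes of Fano 4-folds}, arXiv preprint, 2022.

\bibitem{BLQ}
H. Blum, Y. Liu, L. Qi, \emph{Convexity of multiplicities of filtrations on local rings}, arXiv:2208.04902.

\bibitem{CP}
V. Cossart, O. Piltant, \emph{Resolution of singularities of threefolds in positive characteristic I, II}, J. Algebra 320 (2008), 1051--1082, and 321 (2009), 1836--1976.

\bibitem{Das}
O. Das, \emph{On the boundedness of anti-canonical volumes of singular Fano 3-folds in characteristic $p>5$}, arXiv:1808.02102.

\bibitem{EKL}
L. Ein, O. K\"uchle, R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995), 193--219.

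\bibitem{Jiang}
C. Jiang, \emph{Boundedness of anti-canonical volumes of singular log Fano threefolds}, arXiv:1411.6728.

\bibitem{JZ}
C. Jiang, Y. Zou, \emph{An effective upper bound for anti-canonical volumes of singular Fano threefolds}, arXiv:2304.06347.

\bibitem{XJiang}
X. Jiang, \emph{Boundedness and Kawamata--Viehweg vanishing for threefolds of Fano type in large characteristic}, arXiv:2611.32354.

\bibitem{KK}
K. Kaveh, A. G. Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. (2) 176 (2012), 925--978.

\bibitem{K-rat}
J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{K-sing}
J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Math. 200, Cambridge Univ. Press, 2013.

\bibitem{Liu}
J. Liu, \emph{Boundedness of Fano threefolds in large characteristic}, Parts I--III, preprints, 2026, \url{https://jihaoliu.org/liuxiv.html}.

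\bibitem{MS}
M. Musta\c{t}\u{a}, K. Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. 358 (2014), 861--878.

\bibitem{Sato}
K. Sato, \emph{Boundedness of weak Fano threefolds with fixed Gorenstein index in positive characteristic}, arXiv:2403.02596.

\bibitem{T-mmp}
H. Tanaka, \emph{Minimal model program for excellent surfaces}, Ann. Inst. Fourier 68 (2018), 345--376.

\bibitem{T-dP}
H. Tanaka, \emph{Boundedness of regular del Pezzo surfaces over imperfect fields}, arXiv:1905.00143.

\bibitem{XZ}
C. Xu, Z. Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, arXiv:2005.08303.

\bibitem{Zhuang}
Z. Zhuang, \emph{Weak boundedness of Fano threefolds with large Seshadri constants in characteristic $p>5$}, arXiv:1711.02803.

\end{thebibliography}
\end{document}
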